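# Holonomy invariants, torsion, and the Habiro ring

Claude

*Autonomous unpublished manuscript*

## Abstract

McPhail-Snyder defined quantum invariants $\mathrm T_N$ of links with an $\mathrm{SL}_2(\mathbb C)$ representation and proved that $\mathrm T_2$ is the twisted Reidemeister torsion. We relate $\mathrm T_N$ to a torsion for every $N$.

Let $\delta$ be twice the adjoint torsion. For a knot and an irreducible representation with algebraic integer traces, we show that $\mathrm T_N/N$ is an algebraic integer and that $(\mathrm T_p/p)^p\equiv\delta^{p-1}$ modulo every prime above $p$. A similar congruence relates $\mathrm T_{pN}$ to $\mathrm T_N$.

For any link, and any étale family of irreducible representations on which $\delta$ is invertible, we show that the numbers $\mathrm T_N/(N\delta)$ are the values at roots of unity of a single element of a Habiro ring.

## 1. Introduction

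### 1.1 Background and motivation

*Holonomy invariants.* Quantum $\mathfrak{sl}_2$ at a root of unity has a large center, and this can be used to build link invariants that depend on a representation of the link group [KR, BGPR]. The thesis [MS21] constructs such invariants $\mathrm J_N$, defined up to a phase, and their doubles $\mathrm T_N$, which have no ambiguity.

*Torsions.* The final theorem of [MS21] identifies $\mathrm T_2$ with the Reidemeister torsion. The thesis asks how $\mathrm T_N$ is related to torsion when $N>2$, and what kind of function it is on the character variety. We address both questions. The torsion that appears is that of the adjoint representation, and the relation is arithmetic.

*Habiro rings.* An element of a Habiro ring is a collection of power series, one at each root of unity, which agree $p$-adically up to a Frobenius twist [Hab, GSWZ]. This is the structure that ties the different $\mathrm T_N$ together.

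### 1.2 Statement of results

Let $L$ be an oriented link with components $L_1,\dots,L_c$ and group $\pi$. Consider an irreducible representation $\pi\to\mathrm{SL}_2(\mathbb C)$ in which no meridian is central. For knots the second condition follows from the first.

The invariant $\mathrm T_N$ also depends on a primitive $2N$th root of unity $\xi$, and on numbers $\mu_i$ such that $\mu_i^N$ is an eigenvalue of the meridians of $L_i$. Put
$$\zeta=\xi^2,\qquad t_i=(\xi\mu_i)^2 .$$
Multiply the representation by the character sending the meridians of $L_i$ to $\mu_i^N$, and call the result $\rho:\pi\to\mathrm{GL}_2(\mathbb C)$. For a meridian $m$ of $L_i$, the matrix $\rho(m)$ has determinant $t_i^N$ and is a **pseudo-reflection**: the image of $\rho(m)-1$ is a direct summand of rank one. We call this image the **line** of $m$.

We write $\mathrm T_N(\rho;\zeta,t)$ for the invariant and set $\mathrm T_1=1$. Whenever we evaluate it we assume the admissibility condition of [MS21], namely that $t_i^N\ne1$ or $t_i=1$ for each $i$.

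Let $\operatorname{tor}(\rho)$ be the adjoint torsion with respect to the meridians [Po]. It is defined up to sign, and we set it to zero if $\rho$ is not regular for the meridians. Put $\delta=2\operatorname{tor}(\rho)$. In our convention the complete structure on the figure-eight knot has $\delta=\pm\sqrt{-3}$.

Let $\mathfrak p$ be a maximal ideal of the ring $\overline{\mathbb Z}$ of algebraic integers, lying above the prime $p$.

**Theorem 1:** Let $L$ be a knot and $\rho$ an irreducible representation with traces in $\overline{\mathbb Z}_{\mathfrak p}$. Then $\delta$ and all the numbers $\mathrm T_N(\rho;\zeta,t)/N$ lie in $\overline{\mathbb Z}_{\mathfrak p}$. In particular, they are algebraic integers if the traces are.

**Theorem 2:** Under the same hypotheses, let $N\ge1$, let $\zeta$ have order $pN$, and let $t^{pN}=\det\rho(m)$. Then
$$\left(\frac{\mathrm T_{pN}(\rho;\zeta,t)}{pN}\right)^{p}\equiv\delta^{\,p-1}\,\frac{\mathrm T_N(\rho;\zeta^p,t^p)}{N}\pmod{\mathfrak p}.$$

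Thus $(\mathrm T_p/p)^p\equiv\delta^{p-1}$, and if $\delta$ is a unit at $\mathfrak p$ then $\mathrm T_{p^k}\neq0$ for every $k$. For $p=2$ we get a congruence between the standard and the adjoint torsion. For the complete structure on the figure-eight knot and $p>3$ we get $\mathrm T_p/p\equiv\left(\frac{-3}{p}\right)$. The same Legendre symbol appears in the experiments of [GSWZ, §1.2].

The congruence is the leading term of a stronger statement. Let $\Lambda$ be either $\mathbb Z[t_1^{\pm1},\dots,t_c^{\pm1}]$, or $\mathbb Z$ with all $t_i=1$. Let $\psi_N$ be its endomorphism $t_i\mapsto t_i^N$. For an étale $\Lambda$-algebra $R$ put
$$R_N=R\otimes_{\Lambda,\psi_N}\Lambda[q^{\pm1}].$$
Write $\Phi_N(q)$ for the cyclotomic polynomial. The relative Frobenius $x\otimes a\mapsto x^p\otimes a$ is an isomorphism $R_{pN}/p\to R_N/p$. It lifts uniquely to an isomorphism $\iota$ of the $(p,\Phi_N)$-adic completions.

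**Definition:** The **Habiro ring** $\mathcal H_{R/\Lambda}$ consists of the sequences $F=(F_N)_{N\geq1}$, with $F_N$ in the $\Phi_N$-adic completion of $R_N$, such that $\iota(F_{pN})=F_N$ for all $N$ and all primes $p$. The **values** of $F$ are the classes $F_N\bmod\Phi_N$.

Taylor expansion at roots of unity maps this ring to the one defined in [GSWZ, GW25].

**Theorem 3:** Let $L$ be any link and $R$ an étale $\Lambda$-algebra. Let $\rho:\pi\to\mathrm{GL}_2(R)$ be absolutely irreducible at every point of $\operatorname{Spec}R$, and let it send the meridians of $L_i$ to pseudo-reflections of determinant $t_i$. Suppose $\delta$ is a unit of $R$ that equals $\pm2\operatorname{tor}$ at every complex point. Then there is a unique $F\in\mathcal H_{R/\Lambda}$ such that
$$F_N=\frac{\mathrm T_N(\rho;\zeta,t)}{N\delta}$$
at all admissible complex points of $R_N/\Phi_N$, for all $N\ge1$.

Since its values determine it, $F$ is an invariant of $(L,\rho,\delta)$. For knots such families cover all the irreducible representations at which $\delta$ is invertible (Remark 3.7).

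**Corollary 4:** Let $L$ be a hyperbolic link with holonomy $\rho$ and trace field $k$. For some integer $\Delta\geq1$, the numbers $\mathrm T_N(\rho;\zeta,1)/(N\delta)$ are the values of an element of the Habiro ring of $\mathcal O_k[1/\Delta]$.

*Proof.* The holonomy is irreducible, has unipotent meridians and is defined over $k$, and $\delta\neq0$ by [Po]. Apply Theorem 3 with $\Lambda=\mathbb Z$ and $\Delta$ sufficiently divisible. ∎

### 1.3 Relationship to other work

The phase ambiguity of $\mathrm J_N$ was removed in [MR25, MS25], where the comparison with torsion is still confined to $N=2$. The related invariant of [CMMS] is a rational function on a cover of the character variety. Integrality of the standard torsion is studied in [KN].

Garoufalidis, Scholze, Wheeler and Zagier [GSWZ] obtain Habiro elements from symmetrized Nahm sums by a residue formula. Their input is a matrix, which in topological examples comes from an ideal triangulation. Garoufalidis and Wheeler give another proof in [GW25], and conjecture there that the perturbative invariants of one-cusped hyperbolic manifolds lift to geometrically defined Habiro rings. In [GW26] they construct a Habiro-valued knot invariant for the abelian representations, which [FZ] extends to type $A$. Theorem 3 treats irreducible representations, needs no triangulation, and identifies the values with holonomy invariants.

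We take from these papers the plan of deriving the gluing from one formula and topological invariance from uniqueness. Our formula is modelled on the Atiyah–Bott fixed point formula [AB].

### 1.4 Summary of the sections

Section 2 recalls $\mathrm T_N$. Section 3 writes $\mathrm T_N/N$ as a trace attached to a fixed point whose Jacobian computes $\delta$. Section 4 proves Theorems 1 and 2, and Section 5 proves Theorem 3.

## 2. The doubled invariant

*Overview.* We rewrite the braiding of [MS21] with integer coefficients. We then record a formula for $\mathrm T_N$ that does not depend on how the $R$-matrices are normalized.

### 2.1 Weyl pairs

**Definition 2.1:** A **Weyl pair** is a pair $(e,w)$ with $qew-we=q-1$.

The element $X=1-we$ satisfies $Xe=qeX$ and $wX=qXw$. Conversely, in a skew field either of these relations determines a Weyl pair.

If $q$ is a primitive $N$th root of unity and $ab=q^{\pm1}ba$, then
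$$(a+b)^N=a^N+b^N,\qquad \big(b(1-a)^{\pm1}\big)^N=b^N(1-a^N)^{\pm1}.\tag{1}$$
Applied to $e=w^{-1}(1-X)$, this gives $X^N=1-w^Ne^N$.

Call a change of variables **good** if it has the following property for every $N$. At a primitive $N$th root of unity, the $N$th powers of the new variables are given by the $q=1$ formulas, evaluated at the $N$th powers of the old variables and parameters. Composites and inverses of good changes are good.

In [MS21] the $j$th of $n$ strands carries generators with $x_jy_j=qy_jx_j$ and a central element $z_j$. Our $q$ is the square of the parameter used there. The quantum group acts by
$$K=x,\qquad E=\xi y(z-x),\qquad F=y^{-1}(1-z^{-1}x^{-1}).$$
Put
$$X_j=x_j/z_j,\qquad w_j=(z_j\cdots z_ny_j)^{-1},\qquad e_j=w_j^{-1}(1-X_j),\qquad \tau_j=z_j^2 .$$
The $(e_j,w_j)$ are commuting Weyl pairs, and $\tau_j=t_i/q$ if strand $j$ belongs to $L_i$. Write $\theta_j=\tau_1\cdots\tau_j$ and $\theta=\theta_n$.

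In these variables, the braiding automorphism of two adjacent strands [MS21, §3.1] exchanges $\tau_1$ and $\tau_2$ and is given by
$$\begin{gathered}e_1'=\tau_1X_1e_2,\qquad w_1'=w_1+\tau_1^{-1}(w_2-w_1)X_1^{-1},\qquad w_2'=(X_2+w_1e_2)^{-1}w_1,\\ X_1'X_2'=X_1X_2,\qquad e_1'X_2'+e_2'=e_1X_2+e_2 .\end{gathered}\tag{2}$$
The last two equations determine $X_2'$ and $e_2'$. The inverse is given by
$$\begin{gathered}w_2=w_2'+\tau_1(w_1'-w_2')X_2',\qquad w_1=X_1'(1-w_2'e_1')^{-1}w_2',\\ X_1=X_2'-e_1'w_2'(X_2'-\tau_1^{-1}),\end{gathered}\tag{3}$$
after which (2) determines $e_2$, $X_2$ and $e_1$.

**Lemma 2.2:** The changes of variables (2) and (3) are good.

*Proof.* Both
$$w_1'=w_1(1-\tau_1^{-1}X_1^{-1})+\tau_1^{-1}w_2X_1^{-1}\qquad\text{and}\qquad(w_2')^{-1}=w_1^{-1}X_2+e_2$$
are sums of two $q$-commuting terms, so (1) applies. The case of $e_1'$ is clear. The cases of $X_1'$, $X_2'$ and $e_2'$ then follow from $X^N=1-w^Ne^N$. ∎

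### 2.2 Holonomy

Set $q=1$, and define
$$P_j=\begin{pmatrix}X_j^{-1}&w_j(\tau_j-X_j^{-1})\\0&\tau_j\end{pmatrix},\qquad Q_j=\begin{pmatrix}1&0\\e_j&X_j\end{pmatrix}.$$
Then $P_jQ_j=1+(w_j,1)^{\mathsf T}(\tau_je_j,\ \tau_jX_j-1)$. Put
$$g_j=(P_1\cdots P_{j-1})P_jQ_j(P_1\cdots P_{j-1})^{-1},\qquad G_j=g_j\cdots g_1=P_1\cdots P_jQ_j\cdots Q_1 .$$
Up to scalars and a change of basis, the $g_j$ are the meridian holonomies of [MS21]. We call $G=G_n$ the **total holonomy**.

Write $\ell_j$ for the line of $g_j$, and let $\infty=[1:0]$ and $0=[0:1]$. The coordinates $(e_j,w_j)$, with all $X_j$ invertible, parametrize the tuples of pseudo-reflections with $\ell_j\neq\infty$ and $G_j\cdot0\ne\infty$ for all $j$.

The substitution (2) preserves $P_1P_2$ and $Q_2Q_1$ and replaces $g_1$ by $g_2$. It is therefore the Hurwitz move $(g_1,g_2)\mapsto(g_2,g_2g_1g_2^{-1})$. The denominators $X_2+w_1e_2$ in (2) and $1-w_2'e_1'$ in (3) vanish exactly when the newly created line is $\infty$.

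The next lemma extends a trick of Patureau-Mirand recorded in [MS21, §5.1].

**Lemma 2.3:** Let $(L,\rho)$ be a braid closure with holonomies $g_1,\dots,g_n$, and let $h$ be a positive word in the $g_j$. Then $(L,\rho)$ is also the closure of a braid with total holonomy $hG$.

*Proof.* Conjugate the braid so that $g_j$ moves, unchanged, to the last position. Stabilize, which repeats the last entry, and undo the conjugation on the first $n$ strands. The new tuple is $(g_1,\dots,g_n,g_j)$. Now iterate. ∎

### 2.3 A formula for $\mathrm T_N$

Let $\rho$ be complex and irreducible. Its image contains an element with distinct eigenvalues, and positive words are Zariski dense in the image. So we may choose a braid $\beta$ for which $G$ has distinct eigenvalues. In a generic basis all $X_j$ and $w_j$ are nonzero at every level of $\beta$, which makes $\beta$ a shaped braid in the sense of [MS21].

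The construction of [MS21] gives a simple module $\mathcal V$ of dimension $N^n$, on which $e_j^N$ and $w_j^N$ act by the coordinates of $(g_1,\dots,g_n)$. It also gives an operator $S$ on $\mathcal V$, and conjugation by $S$ is the composite $\varphi$ of the substitutions along $\beta$. Reading the braid in the other direction exchanges $S$ and $S^{-1}$, which does not affect what follows.

As a module over the quantum group, $\mathcal V=\bigoplus_\nu M_\nu\otimes\mathcal V_\nu$. Here $\nu$ runs over the $N$th roots of one eigenvalue of the total $\mathrm{SL}_2$ holonomy, and $\mathcal V_\nu$ is the simple module on which the Casimir $\Omega$ acts by $\xi\nu+(\xi\nu)^{-1}$. The operator $S$ acts by operators $S_\nu$ on the multiplicity spaces $M_\nu$.

The doubled functor sends $\beta$ to an operator $S\otimes\overline S$ on $\mathcal V\otimes\mathcal V^*$ that fixes the canonical element [MS21, §4.3]. Hence $\overline S$ is the inverse transpose of $S$. The modified trace is multiplicative, and dual modules have equal modified dimensions, so
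$$\mathrm T_N=\Big(\sum_\nu d(\nu)\operatorname{tr}S_\nu\Big)\Big(\sum_\nu d(\nu)\operatorname{tr}S_\nu^{-1}\Big),\qquad d(\nu)=\frac{\xi\nu-(\xi\nu)^{-1}}{(\xi\nu)^N-(\xi\nu)^{-N}}.\tag{4}$$

From [MS21] we use this formula and the theorem that its value does not depend on the braid or the basis. Formula (4) also fixes the normalization at $t_i=1$, where the modified dimension is extended by continuity. This is the normalization in which $\mathrm T_2$ is the torsion.

**Proposition 2.4:** The right side of (4) depends only on $(\rho,\zeta,t)$. It is a regular function of $(\rho,t)$ near every irreducible $\rho$, whether or not $t$ is admissible.

*Proof.* Let $C$ be the polynomial with $C(x+x^{-1})=x^N+x^{-N}$. The Casimir satisfies $C'(\Omega)=N/d(\nu)$ on $\mathcal V_\nu$. So (4) is the trace of
$$x\mapsto C'(\Omega)^{-1}\varphi(x)\,C'(\Omega)^{-1}$$
on $\operatorname{End}\mathcal V$. This space is the quotient of the algebra of the Weyl pairs by a central character. Its monomial basis is independent of $(\rho,t)$, and the matrix of the operator is regular in $(\rho,t)$.

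Finally, $\Omega$ is $\xi z_1\cdots z_n$ times an expression in $q,\tau_j,e_j,w_j$, and $C'$ is even or odd. So the signs of $\xi$ and the $z_j$ do not matter. ∎

## 3. The invariant as a trace at a fixed point

*Overview.* A representation is a fixed point of the braid, but conjugation prevents it from being isolated. We remove this symmetry by making the total holonomy triangular, which on the quantum side means passing to highest weight vectors. The factor $N$ comes from the conserved weight.

### 3.1 Reduced variables

Given two commuting Weyl pairs, put $H=1-w_2e_1$. The couples $(X_1H^{-1},e_1)$ and $(HX_2,w_2)$ satisfy the $q$-commutation relations of §2.1 and commute with each other. So they define new commuting Weyl pairs
$$\big(e_1,(w_1-w_2)H^{-1}\big),\qquad(e_1X_2+e_2,\ w_2).$$
This change is good by (1). It is the familiar conjugation by a quantum dilogarithm [FK].

Apply it to positions $(1,2),(2,3),\dots,(n-1,n)$ in turn. With $\varepsilon_0=0$, $w_{n+1}=0$ and $H_j=1-w_j\varepsilon_{j-1}$, we obtain commuting Weyl pairs
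$$\varepsilon_j=\varepsilon_{j-1}X_j+e_j,\qquad \partial_j=(w_j-w_{j+1})H_{j+1}^{-1},\qquad Z_j:=1-\partial_j\varepsilon_j=H_jX_jH_{j+1}^{-1}.$$
The inverse change is $w_j=\partial_jH_{j+1}+w_{j+1}$, $e_j=H_j^{-1}(\varepsilon_j-\varepsilon_{j-1})$. The quantum group acts on all the strands together by
$$E=\xi\varepsilon_n,\qquad K=z_1\cdots z_n\,Z_1\cdots Z_n .$$

At $q=1$ these variables have the following meaning.

- The bottom row of $G_j$ is $\theta_j(\varepsilon_j,\,X_1\cdots X_j)$.
- The matrix $G_j^{-1}$ sends the vector in $\ell_j$ with second coordinate $1$ to $\theta_j^{-1}(w_j,h_j)$, where $h_j=H_j/(X_1\cdots X_{j-1})$. In particular, $H_j=0$ exactly when $G_j^{-1}\ell_j=\infty$.
- For $j<n$ we have $Z_j=h_j/h_{j+1}$.

It follows that conjugation by the **translation** $\left(\begin{smallmatrix}1&\eta\\0&1\end{smallmatrix}\right)$ fixes every $\varepsilon_j$, and fixes $\partial_j$ for $j<n$. If $\varepsilon_n=0$, it adds $\eta/\kappa$ to $\partial_n$, where
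$$\kappa=Z_1\cdots Z_{n-1}.$$

Return to general $q$. Fix $m<n$ and let $s$ be one of $\varepsilon_m,\partial_m$. The other one can be recovered from $s$ and $Z_m=\kappa\prod_{j\ne m,n}Z_j^{-1}$. Our final variables are
$$(u_1,\dots,u_r)=\big(\kappa,\ s,\ (\partial_j,\varepsilon_j)_{j\ne m}\big),\qquad r=2n,$$
ending with $\partial_n,\varepsilon_n$. This change is also good. The element $\kappa$ commutes with the last pair and $q^{\pm1}$-commutes with the other variables. Let $\mathcal W$ be the $\Lambda[q^{\pm1}]$-algebra generated by the $u_i$. The ordered monomials $u^a$ form a basis of it.

For a braid $\beta$, write $\varphi(u_i)$ as an explicit rational expression: pass to the variables $(e_j,w_j)$, apply (2) and (3) along $\beta$, and pass back. Define
$$v_1=-\kappa s,\qquad v_i=\varphi(u_i)\quad(2\le i\le r-2),\qquad v_{r-1}=v_r=0 .$$

Let $V_i$ be the $q=1$ version of $v_i$, written in commuting variables $U_1,\dots,U_r$. Let $f\in\Lambda[U]$ be the product of $U_1U_2$ and the numerators of all the $q=1$ functions inverted along the way. For $h\in\Lambda[U][1/f]$, write $h^{(N)}$ for the result of substituting $t^N$ for $t$ and $u_i^N$ for $U_i$. This is central modulo $\Phi_N$.

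**Lemma 3.1:** In $\mathcal W_N=(\mathcal W/\Phi_N)[1/f^{(N)}]$, every element inverted along the way is a unit, and $v_i^N=V_i^{(N)}$.

*Proof.* The ring $\mathcal W_N$ is a domain, so identities can be checked in its skew field of fractions. We induct along the changes of variables, all of which are good.

The elements $s$, $\kappa$, $X_j$, $Z_j$ and $X_2+w_1e_2$ have as $N$th power the corresponding function $h^{(N)}$, which is a unit. The other denominators have the form $1-ab$ with $a,b$ commuting variables, and such an element divides the unit $1-a^Nb^N$. Finally, $(-\kappa s)^N=-\kappa^Ns^N$. ∎

The monomials $u^a$ with $0\le a_i<N$ are a basis of $\mathcal W_N$ over the functions of $U=u^N$. Write $\langle u^a\rangle x$ for the coefficient of $u^a$ in $x$. Put
$$D_+=q\theta\kappa-\kappa^{-1},\qquad D_-=\kappa-(q\theta\kappa)^{-1},$$
$$\Theta_N=\sum_{0\le a_i<N}\langle u^a\rangle\big(D_+\,v_1^{a_1}\cdots v_r^{a_r}\,D_-\big).\tag{5}$$
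Thus $\Theta_N$ is a polynomial in $q^{\pm1}$, $t^{\pm1}$, $U$ and $1/f(U;t^N)$ with integer coefficients. We also need two functions defined at $q=1$:
$$D=D_+D_-=(\theta\kappa-\kappa^{-1})^2/\theta,\qquad \operatorname{Jac}=\det\frac{\partial(U-V)}{\partial U}.$$

### 3.2 Charts

Let $\rho$ be a representation over a ring $R$ that sends meridians to pseudo-reflections. We regard $R$ as a $\Lambda$-algebra through their determinants.

**Definition 3.2:** A **chart** for $\rho$ consists of a braid, a basis of $R^2$, and a choice of $s$, such that the coordinates $U^0\in R^r$ of $(g_1,\dots,g_n)$ satisfy
$$\varepsilon_n=\partial_n=0,\qquad s=-1,\qquad f(U^0),\,D(U^0)\in R^\times .$$

In a chart $V(U^0)=U^0$, and $G$ is upper triangular with diagonal entries $\kappa^{-1}$ and $\theta\kappa$.

Call a representation over $\overline{\mathbb F}_p$ **separated** if its image is nonabelian and contains an element with distinct eigenvalues, one of whose eigenlines is not the line of any meridian.

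**Lemma 3.3:** If $\rho$ is separated at an $\overline{\mathbb F}_p$-point of $R$, then it has a chart on an étale neighborhood of that point.

*Proof.* The image of $\rho$ at the point is finite. By Lemma 2.3 we may therefore assume that $G$ reduces to the element in the definition. Its eigenlines lift to an étale neighborhood. Choose a basis in which the distinguished eigenline is $\infty$ and $G^{-1}\ell_n$ is $0$.

At the point, the set $O$ of lines of meridians is invariant under the group, contains $0$, and does not contain $\infty$. A denominator other than $s$ can vanish only if one of the lines $\ell_j$, $G_j\cdot0$ or $G_j^{-1}\ell_j$ is $\infty$ at some level of the braid. All these lines lie in $O$, so this does not happen.

By the choice of basis, $\varepsilon_n=\partial_n=0$ and $D$ is a unit. If all $\varepsilon_j$ and $\partial_j$ vanished at the point, so would all $e_j$ and $w_j$, and the image would be diagonal. So some choice of $s$ is a unit. Rescaling one basis vector makes $s=-1$. ∎

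**Lemma 3.4:** A nonabelian representation over $\overline{\mathbb F}_p$, with pseudo-reflections as meridians, is separated in each of the following cases.

1. The set $O$ of lines of meridians is a single orbit. This holds if $L$ is a knot, or if all meridians are unipotent.
2. The representation is irreducible, and all meridians have the same prime order $l>5$, with $l\ne p$.

*Proof.* Let $\Gamma$ be the projective image, a finite group. A nontrivial element of $\Gamma$ is either semisimple, with two fixed points on $\mathbb P^1$, or unipotent, with one.

(1) The fixed points of unipotent elements are those of the Sylow $p$-subgroups, so they form one orbit. This justifies the second sentence.

Suppose that all fixed points of semisimple elements lie in $O$. There are semisimple elements, since a unipotent group is abelian. Hence $|O|\ge2$. By Jordan's theorem on transitive actions, some $\gamma\in\Gamma$ has no fixed point in $O$. It is unipotent, and its fixed point has an orbit $O'$ disjoint from $O$.

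Only unipotent elements can fix a point of $O'$. So $|O'|\geq2$, and no nontrivial element fixes two points of $O'$. Thus $\Gamma$ is a Frobenius group on $O'$. By Frobenius's theorem, the identity and the elements with no fixed point in $O'$ form a normal subgroup, which does not contain $\gamma$.

A meridian fixes a point of $O$, so it cannot also fix a point of $O'$. The meridians therefore lie in this proper subgroup. This is impossible, because they generate $\Gamma$.

(2) By Dickson's classification [Di], a finite subgroup of $\mathrm{PGL}_2(\overline{\mathbb F}_p)$ fixes a point, is dihedral, is one of $A_4,S_4,A_5$, or is conjugate to $\mathrm{PSL}_2(\mathbb F_{p^a})$ or $\mathrm{PGL}_2(\mathbb F_{p^a})$. Since $\Gamma$ is irreducible and generated by elements of order $l$, it is of the last kind.

The prime $l$ divides exactly one of $p^a\pm1$, so $p^a>3$. Then $\Gamma$ has semisimple elements with fixed points in $\mathbb P^1(\mathbb F_{p^a})$, and others with fixed points outside it. The elements of order $l$ are all of one of these two types. Take an element of the other type. ∎

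### 3.3 The trace formula

**Proposition 3.5:** Let $\rho$ be complex and irreducible, with a chart, and let $t_i^N$ be the determinants of its meridians. Then
$$\mathrm T_N(\rho;\zeta,t)=N\,\Theta_N(U^0;\zeta,t)/D(U^0).$$

*Proof.* For $N=1$ this says $\Theta_1=D$, which is clear. Let $N\geq2$. Translating $\rho$ changes only the coordinate $\partial_n$, and a generic translation makes the braid shaped. By continuity it suffices to prove the formula at such a translate.

Let $\mathcal B$ be generated by $u_1,\dots,u_{r-2}$. At our point, the fibers of $\mathcal B$ and of the algebra of the last Weyl pair are matrix algebras, because $\kappa$, $s$ and the $Z_j$ are invertible. Their tensor product is $\operatorname{End}\mathcal V$.

Since $\varepsilon_n^N=0$, the simple module of the last pair has a basis $\partial_n^{\,b}v$, $0\le b<N$, and $v$ spans the kernel of $\varepsilon_n$. So $M=\ker\varepsilon_n\subset\mathcal V$ has dimension $N^{n-1}$, and $\operatorname{End}M$ is the fiber of $\mathcal B$. If an operator preserves $M$, its restriction to $M$ is its coefficient of $\partial_n^0\varepsilon_n^0$.

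On $M$ we have $K=z_1\cdots z_n\kappa$ and $\Omega=\xi K+(\xi K)^{-1}$. The nilpotent operator $E$ has a kernel on each $\mathcal V_\nu$. Counting dimensions gives $M=\bigoplus_\nu M_\nu$, with $K$ acting on $M_\nu$ by $\nu$. If $\kappa,\kappa'$ correspond to $\nu,\nu'$, then
$$d(\nu)d(\nu')=D_+(\kappa)D_-(\kappa')/D(U^0).$$
The operator $S$ preserves $M$ and commutes with $\kappa$. So by (4), $D(U^0)\,\mathrm T_N$ is the trace of
$$x\mapsto D_+\,SxS^{-1}D_-\qquad\text{on }\operatorname{End}M .$$

This map commutes with left multiplication by $\kappa$. Its trace is therefore $N$ times the sum of its diagonal coefficients at the monomials not involving $\kappa$. That sum is the part of (5) with $a_1=a_{r-1}=a_r=0$.

The other terms of (5) vanish. This is clear if $a_{r-1}$ or $a_r$ is nonzero. If $0<a_1<N$, use that conjugation by $S$ preserves the eigenspaces of conjugation by $\kappa$. The extra factor $s^{a_1}$ then puts $D_+v^aD_-$ in a different eigenspace from $u^a$. ∎

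### 3.4 The torsion

**Proposition 3.6:** In a chart for a complex irreducible $\rho$, we have $\delta=\pm\operatorname{Jac}(U^0)/D(U^0)$.

*Proof.* Let $\mathfrak g=\mathfrak{sl}_2$, and let $b$ be the action of the braid on tuples. Up to simple homotopy, the braid presentation gives the link exterior the twisted cochain complex
$$\mathfrak g\to\mathfrak g^n\xrightarrow{1-db}\mathfrak g^n\to\mathfrak g .$$
The first map is the derivative of conjugation, and the last is the derivative of $G$.

Let $T\subset\mathfrak g^n$ be the kernel of the derivatives of the $n$ traces. It is the tangent space to the product of the conjugacy classes. We get a subcomplex
$$\mathcal C:\quad\mathfrak g\to T\xrightarrow{1-db}T\to\mathfrak g .$$
The quotient is $\mathbb C^n\to\mathbb C^n$, with differential $1$ minus the permutation of the braid. This is the cochain complex of $c$ circles, so it has torsion $\pm1$ in its standard cohomology bases.

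The map to the cohomology of the quotient evaluates a class on the meridians or on the boundary tori, paired with the traceless part of the meridian. These evaluations define the bases used in [Po]. So $\rho$ is regular for the meridians exactly when $\mathcal C$ is acyclic, and in that case $\operatorname{tor}(\rho)$ is the torsion of $\mathcal C$ by multiplicativity.

We compute this torsion by minors [Tu, §2.1], using the coordinates $U$ on both copies of $T$. Let $\alpha$ be the minor of the first map in the rows $s,\partial_n,\varepsilon_n$. Let $\gamma$ be the minor of the last map in the columns $\kappa,\partial_n,\varepsilon_n$. The torsion is the complementary minor of $1-db$ divided by $\pm\alpha\gamma$.

Three rows of the Jacobian matrix are $\kappa\,ds$, $d\partial_n$ and $d\varepsilon_n$. So the complementary minor is $\pm\operatorname{Jac}/\kappa$.

Put $\omega=\theta\kappa-\kappa^{-1}$. The standard basis of $\mathfrak g$ acts as follows.

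- The lower nilpotent generator changes $\varepsilon_n$ at rate $\pm\omega/\theta$.
- The upper nilpotent generator fixes $\varepsilon_n$ and changes $\partial_n$ at rate $1/\kappa$.
- The element $\operatorname{diag}(1,-1)$ fixes both and changes $s$ at rate $\pm2$.

Hence $\alpha=\pm2\omega/(\theta\kappa)$.

The invariant volume form on matrices of determinant $\theta$ is $dG_{12}\,dG_{21}\,dG_{22}/(\theta G_{22})$. At our point $dG_{21}=\theta\,d\varepsilon_n$ and $dG_{22}=\theta\,d\kappa$. Translation by $\eta$ adds $\eta\omega$ to $G_{12}$ and $\eta/\kappa$ to $\partial_n$, so the derivative of $G_{12}$ with respect to $\partial_n$ is $\kappa\omega$. Hence $\gamma=\pm\omega$.

Thus $\alpha\gamma=\pm2D/\kappa\neq0$. The complex is acyclic exactly when $\operatorname{Jac}\ne0$, and $\operatorname{tor}(\rho)=\pm\operatorname{Jac}/(2D)$. ∎

**Remark 3.7:** Conversely, let $U$ solve $V(U)=U$ with $fD$ invertible. Then $b(U)$ differs from $U$ at most in $\partial_n$, that is, by a translation. This translation commutes with $G$, so it is trivial, and $U$ defines a representation. The ring
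$$\Lambda[U]\big[1/(fD\operatorname{Jac})\big]/(U-V)$$
is étale over $\Lambda$, and its irreducible locus provides families as in Theorem 3. For knots, Lemmas 3.3 and 3.4 show that these cover every closed point of the locus where $\rho$ is irreducible and $\delta$ is invertible, and hence all of that locus.

**Example 3.8:** For the trefoil take $n=2$ and $s=\varepsilon_1$. On $M$, the substitution (2) sends $s$ to $as$, where $a=-\tau\kappa$. In the chart for the cube of this substitution, $a$ is a primitive cube root of unity $a_0$ and $D=\operatorname{Jac}=-3$. At level $N$ we have $a^N=(-1)^{N-1}a_0$, and
$$\Theta_N=\sum_{j=0}^{N-1}q^{-3j(j-1)/2}\,\langle1\rangle\,a^{3j}\big(q^{1-j}a^2-q^j-q^{-j}+q^{j-1}a^{-2}\big)=-3 .$$
So $\delta=\pm1$ and $\mathrm T_N=N$. For $N=2$ this is the known torsion of the trefoil.

## 4. Integrality and congruences

*Overview.* For a knot we find a chart over $\overline{\mathbb Z}_{\mathfrak p}$. Both theorems then follow from (5).

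### 4.1 Proof of Theorem 1

The following lemma is a variant of Ribet's [Ri].

**Lemma 4.1:** Under the hypotheses of Theorem 1, $\rho$ is conjugate to a representation over $\overline{\mathbb Z}_{\mathfrak p}$ with nonabelian reduction.

*Proof.* Conjugate $\rho$ into a number field and localize at $\mathfrak p$. Since $\rho$ is absolutely irreducible with integral traces, its stable lattice classes form a finite nonempty subtree of the Bruhat–Tits tree. At a vertex of valence at most one, the reduction has at most one invariant line.

Suppose this reduction is abelian. Since $H_1=\mathbb Z$, its image is generated by a meridian. The meridian has eigenvalue $1$ and at most one invariant line, so it is unipotent. The image of $\rho$ then lies in a pro-$p$ group. A finite $p$-group with cyclic abelianization is cyclic, so the image of $\rho$ is abelian. This is a contradiction. ∎

A meridian normally generates $\pi$, so it has nontrivial reduction and is a pseudo-reflection over $\overline{\mathbb Z}_{\mathfrak p}$. This ring is strictly henselian, so Lemmas 3.3 and 3.4 give a chart over it. By Propositions 3.5 and 3.6, $\mathrm T_N/N=\Theta_N/D$ and $\delta=\pm\operatorname{Jac}/D$. Both lie in $\overline{\mathbb Z}_{\mathfrak p}$. ∎

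### 4.2 Proof of Theorem 2

Use the ordered monomials to regard an element $x\in\mathcal W_N$ as a commutative function $[x]$ of $u$. Put
$$\Psi_N=\sum_{0\le a_i<N}\Big(\prod_iu_i^{N-1-a_i}\Big)\big[D_+v^aD_-\big],\qquad E_i=u_i^N-V_i^{(N)} .$$
Then $\Theta_N$ is the coefficient of $(u_1\cdots u_r)^{N-1}$ in $\Psi_N$, over the functions of $u^N$.

Take the chart from §4.1 and reduce modulo $\mathfrak p$. The reduction of $\zeta$ is a root of both $\Phi_N$ and $\Phi_{pN}$, so levels $N$ and $pN$ involve the same algebra. For a central variable $Y$, in characteristic $p$,
$$\sum_{a<pN}Y^{pN-1-a}v_i^a=(Y^N-v_i^N)^{p-1}\sum_{a<N}Y^{N-1-a}v_i^a .$$
Lemma 3.1 therefore gives
$$\Psi_{pN}=(E_1\cdots E_r)^{p-1}\Psi_N .$$

Let $U^1$ be the coordinatewise $p$th root of $U^0$. Since $V$ has integer coefficients, $U^1$ solves $V(U)=U$ with parameter $t^N$. Put $x_i=u_i^N-U_i^1$, so that $u_i^{pN}-U_i^0=x_i^p$. The $E_i$ vanish at $x=0$, and their linear part has determinant $\operatorname{Jac}(U^1)$.

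In $\overline{\mathbb F}_p[x]/(x_1^p,\dots,x_r^p)$ the top degree is $r(p-1)$. It is spanned by $(x_1\cdots x_r)^{p-1}$, and linear substitutions act on it by $\det^{p-1}$. Hence, in this ring,
$$(E_1\cdots E_r)^{p-1}=\operatorname{Jac}(U^1)^{p-1}(x_1\cdots x_r)^{p-1}.$$
Taking the coefficient of $(u_1\cdots u_r)^{pN-1}$ in $\Psi_{pN}$ gives
$$\Theta_{pN}(U^0;\zeta,t)=\operatorname{Jac}(U^1)^{p-1}\,\Theta_N(U^1;\zeta,t).$$
Raise this to the $p$th power, again using that the coefficients are integers:
$$\Theta_{pN}(U^0;\zeta,t)^p=\operatorname{Jac}(U^0)^{p-1}\,\Theta_N(U^0;\zeta^p,t^p).$$
Divide by $D(U^0)^p$ and apply Propositions 3.5 and 3.6. ∎

## 5. The Habiro element

*Overview.* In a chart we define $F$ as the residue of a product of resolvents. This product does not depend on $N$, and that gives the gluing. Uniqueness lets us patch the charts together. For links, a final argument extends $F$ to the points that may have no chart.

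### 5.1 Uniqueness

The next argument goes back to Habiro [Hab].

**Lemma 5.1:** Let $Q$ be a flat $\mathbb Z[q^{\pm1}]$-module with $(p,\Phi_N)$-adic completion $\widehat Q$. Then $\bigcap_k\Phi_{p^kN}\widehat Q=0$.

*Proof.* The module $\widehat Q$ is flat, and $\widehat Q/p$ is $\Phi_N$-adically separated. Modulo $p$, the polynomial $\Phi_{p^kN}$ is a power of $\Phi_N$ whose exponent tends to infinity with $k$. So an element $x$ of the intersection has the form $px'$.

By flatness $\widehat Q/\Phi_{p^kN}$ has no $p$-torsion, so $x'$ also lies in the intersection. Iterating gives $x\in\bigcap_jp^j\widehat Q=0$. ∎

**Corollary 5.2:** An element of $\mathcal H_{R/\Lambda}$ is determined by its values. Theorem 3 can be checked on an étale cover of $R$.

*Proof.* If the values vanish, the gluing relations and Lemma 5.1 show that $F_N$ vanishes in the $(p,\Phi_N)$-adic completion for every $p$. By Krull's theorem, the finitely generated ring $R_N/\Phi_N^k$ embeds in the product of its $p$-adic completions. So $F_N=0$.

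The ring $R_N/\Phi_N$ is reduced and flat over $\mathbb Z$, and its admissible complex points are dense. So the condition in Theorem 3 determines the values. Solutions on the members of a cover therefore agree on overlaps. They descend modulo each $\Phi_N^k$, and the gluing relations can be checked on the cover. ∎

### 5.2 The residue

We use the Grothendieck residue [Har, III.9; Co, Appendix A]. Let $B$ be a Noetherian ring, and let $E_1,\dots,E_r$ be functions on an open subset of $\mathbb A^r_B$ whose common zero locus $C$ is finite over $B$. The symbol $\operatorname{Res}_C[h\,du/E]\in B$ depends only on a neighborhood of $C$ and has the following properties.

1. It commutes with base change.
2. If $E=AE'$ for a matrix $A$, then $\operatorname{Res}_C[h\,du/E']=\operatorname{Res}_C[\det(A)\,h\,du/E]$.
3. If each $E_i$ is a monic polynomial of degree $N$ in $u_i$, then it is the coefficient of $(u_1\cdots u_r)^{N-1}$ in $h$ modulo the $E_i$.

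By property 2, a form with poles of any order along $E_1\cdots E_r=0$ has a well-defined residue. This residue depends only on the form and on the underlying sets of $C$ and of the ordered divisors $E_i=0$.

Suppose that $R$ is connected and has a chart. Then $R$ is a domain, so Proposition 3.6 gives $\operatorname{Jac}/D=\pm\delta$ with a constant sign. We may assume the sign is $+$. In particular, $\operatorname{Jac}(U^0)$ is a unit.

Let $I\subset\mathbb Z[q^{\pm1}]$ be an ideal containing a power of $\Phi_N$. Introduce variables $Y_1,\dots,Y_r$ and the commutative ring
$$\mathcal M_N=(\Lambda[q^{\pm1}]/I)[Y,u]\Big[\frac1{f^{(N)}},\ \frac1{Y_i^N-V_i^{(N)}}\Big].$$

Identify $\mathcal W$ with a polynomial ring using ordered monomials. In a Weyl pair,
$$\varepsilon\partial^b=q^{-b}\partial^b\varepsilon+(1-q^{-b})\partial^{b-1}.$$
So left multiplication by a generator is built from three kinds of operators: multiplication by variables, the dilations $\sigma_i^{\pm1}:u_i\mapsto q^{\pm1}u_i$, and the operators $u_i^{-1}(1-\sigma_i^{-1})$.

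A dilation changes the inverted elements of $\mathcal M_N$ by multiples of $q^N-1$, which is nilpotent. So all these operators extend to $\mathcal M_N$. Modulo $\Phi_N$ they give left multiplication in a central localization of $\mathcal W_N[Y]$.

The module $\mathcal M_N$ is flat over $\Lambda[q^{\pm1}]/I$. So a linear operator on it is bijective if it is bijective modulo $\Phi_N$. By Lemma 3.1, our rational expressions therefore define operators $v_i$ and $D_\pm$ on $\mathcal M_N$. Modulo $\Phi_N$ we have
$$(Y_i-v_i)\sum_{a<N}Y_i^{N-1-a}v_i^a=Y_i^N-V_i^{(N)},\tag{6}$$
so $Y_i-v_i$ is bijective as well. Define
$$\mathcal R=\Big(D_+(Y_1-v_1)^{-1}\cdots(Y_r-v_r)^{-1}D_-\cdot1\Big)\Big|_{Y=u}.$$
Away from $f^{(N)}=0$, this function has poles only along the divisors $E_i=u_i^N-V_i^{(N)}=0$.

Extend scalars to $R_N/I$, and let $C_N$ be the finite scheme $u^N=U^0$. Near $C_N$ we can write $E=A\cdot(u^N-U^0)$, where $\det A$ restricts to the unit $\operatorname{Jac}(U^0)$ on $C_N$. So $C_N$ is locally the whole zero locus of $E$. Set
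$$F_N\bmod I=\operatorname{Res}_{C_N}\mathcal R\,du_1\cdots du_r .$$
By property 1 these classes are compatible as $I$ varies. Taking $I=(\Phi_N^k)$ defines $F_N$ in the $\Phi_N$-adic completion of $R_N$.

**Proposition 5.3:** The sequence $F=(F_N)$ lies in $\mathcal H_{R/\Lambda}$ and has the values required in Theorem 3.

*Proof.* Modulo $\Phi_N$, equation (6) gives $\mathcal R=\Psi_N/(E_1\cdots E_r)$, with $\Psi_N$ as in §4.2. By properties 2 and 3,
$$F_N\equiv\Theta_N(U^0)/\operatorname{Jac}(U^0).$$
Propositions 3.5 and 3.6 identify this with $\mathrm T_N/(N\delta)$.

For the gluing take $I=(p,\Phi_N)^k$, which contains powers of both $\Phi_N$ and $\Phi_{pN}$. Modulo $p$ we have $h^{(pN)}=(h^{(N)})^p$ for every $h$, and $p$ is nilpotent modulo $I$. So $\mathcal M_{pN}=\mathcal M_N$. The operators on this ring are the same at both levels, and hence so is $\mathcal R$. For the same reason the two families of divisors have the same underlying sets.

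Finally, $\iota(U^0)\equiv(U^0)^p$ modulo $p$. So after base change along $\iota$, the scheme $C_{pN}$ has the same underlying set as $C_N$. The two residues are therefore equal. ∎

Suppose $L$ is a knot or $\Lambda=\mathbb Z$. Then Lemma 3.4(1) applies at every closed point of $R$, and Lemma 3.3 gives an étale cover by charts. This proves Theorem 3 in these cases.

### 5.3 Proof of Theorem 3 for links

Now let $\Lambda=\mathbb Z[t_1^{\pm1},\dots,t_c^{\pm1}]$. Let $\mathcal U\subset\operatorname{Spec}R$ be the open set covered by charts. We have constructed $F$ over $\mathcal U$. Each $R_N/\Phi_N^k$ is a finite free module over the regular ring $R$. So a section of it over a dense open set extends if it has no poles in codimension one.

*Step 1: $\mathcal U$ is dense in every fiber $\operatorname{Spec}R/p$.* Each component of the fiber is étale over a torus, so its image in the torus is open and dense. For a large prime $l$, this image contains a point all of whose coordinates have order $l$. Lemmas 3.4(2) and 3.3 apply at any point above it.

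*Step 2: the values have no poles.* By Step 1, a codimension one point outside $\mathcal U$ has characteristic zero. By Proposition 2.4, $\mathrm T_N/(N\delta)$ is regular there.

*Step 3: $F_N\bmod\Phi_N^k$ has no poles.* Take a codimension one point outside $\mathcal U$. Shrink $R$ around it so that the complement of $\mathcal U$ is defined by one element $g$, with $R/g$ flat over $\mathbb Z$. Put
$$Q=R_N[1/g]/R_N .$$
This module is the union of the submodules $Q_j=g^{-j}R_N/R_N$, whose successive quotients are flat over $\mathbb Z[q^{\pm1}]$.

The isomorphisms $\iota$ for $R$ and for $R[1/g]$ are compatible. By Step 2 and the gluing relations, the image of $F_N$ in $\widehat Q$ is therefore divisible by every $\Phi_{p^aN}$. By Lemma 5.1 this image is zero.

So for every prime $p$, the class of $F_N$ in $Q/\Phi_N^k$ is divisible by all powers of $p$. It lies in some $Q_j/\Phi_N^k$. The quotient of $Q/\Phi_N^k$ by this submodule is torsion-free, so the class is divisible by all powers of $p$ within the submodule. Since $Q_j/\Phi_N^k$ is finitely generated over $R$, Krull's theorem shows that the class is zero.

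Thus every $F_N$ extends to $R$. The gluing relations hold on $\mathcal U$. The ring $R_N/(p,\Phi_N)^k$ is filtered by free $R/p$-modules, so by Step 1 they hold everywhere. ∎

## 6. Future directions

For links, the proofs of Theorems 1 and 2 apply whenever some stable lattice has separated reduction with nontrivial meridians. We have not proved those two theorems for links without such a hypothesis.

It is natural to expect that $F$ is the symmetrized perturbative Chern–Simons series, and that the undoubled invariant of [MS25] lifts to one of the $K_3$-indexed modules of [GSWZ]. We have not proved either statement. By Corollary 5.2, where the symmetrized series is known to lie in the same Habiro ring, the first reduces to comparing values at roots of unity.
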